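# Area-contracting maps and positive scalar curvature without a spin assumption

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Write $|\Lambda^2df|$ for the largest factor by which $df$ expands areas.

**Previous results.** Gromov and Lawson proved that a closed spin manifold with $\mathrm{scal}\ge n(n-1)$ has no map to $S^n$ of nonzero degree and small area dilation. Llarull found the sharp constant. Gromov's long neck problem is the version with boundary. It was solved for spin manifolds by Cecchini, by Cecchini and Zeidler, and by Shi in the source paper.

Without spin, the results I know control *lengths*. They include Gromov's torical band estimates and the sharp four-dimensional theorem of Cecchini–Wang–Xie–Zhu. Work of Schoen–Yau, Lohkamp, Bi–Hao–He–Shi–Zhu and Brendle–Wang extends minimal hypersurface methods to high dimensions. These methods do not apply to area-contracting maps, whose Lipschitz constants can be arbitrarily large.

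Gromov asks in *Four lectures on scalar curvature* whether spin is needed in the area inequalities. To my knowledge, no inequality of this kind for all $n$-manifolds, with any constant, was known for any $n\ge4$. We prove one.

**Theorem 1.** For each $n\ge3$ there are $\delta_n,l_n>0$ with the following property. Let $(M^n,g)$ be compact and oriented, possibly with boundary, with $\mathrm{scal}\ge n(n-1)$. If $f:M\to S^n$ is smooth and
$$|\Lambda^2df|\le\delta_n,\qquad \operatorname{dist}(\operatorname{supp}df,\partial M)\ge l_n,$$
then $\deg f=0$.

By exhaustion, the theorem also holds on complete manifolds for maps locally constant at infinity. In particular, closed area-enlargeable manifolds carry no positive scalar curvature metric, with no spin condition on their covers.

**Scope.** I do not obtain the sharp constants of the spin case. The proof also bounds the rational filling radius and excludes positive scalar curvature on closed aspherical manifolds (§6). Chodosh–Li and Gromov proved the latter for $n=4,5$. I have an unverified recollection of 2026 announcements of such results using iterated graph deformations, so I claim no priority for these by-products or for Theorem A. The results claimed as new are Theorem 1 and Theorem B. All attributions are from memory.

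### Notation and tools

Let $X$ be a closed manifold of dimension $n\ge3$. A *weight* is a smooth measure $\mu=e^{-\phi}dV_g$. The operators $\operatorname{div}$ and $\Delta$ are weighted, while $\operatorname{div}_g$ and $\Delta_g$ are not. Following Bakry–Émery and Perelman, put
$$\mathrm{Ric}_\mu=\mathrm{Ric}+\nabla^2\phi,\qquad R(g,\mu)=\mathrm{scal}_g+2\Delta_g\phi-|d\phi|^2 .$$
For $\chi>0$ and $\lambda=\chi^{4/(n-2)}$, direct computation gives
$$R(g,\chi^2\mu)=R(g,\mu)-\frac{4\Delta\chi}{\chi},\qquad \lambda R(\lambda g,\lambda\mu)=R(g,\mu)-\frac4{n-2}\frac{\Delta_g\chi}{\chi}.\tag{1}$$
For a continuous function $V$, write $g\succ V$ if $R(g,\mu)>V$ for some weight. Write $\alpha\sim\alpha'$ if $\alpha-\alpha'$ is exact.

**Theorem A.** Given a weight $\mu$, smooth 1-Lipschitz functions $u_1,\dots,u_N$ on $(X,g)$, and $D,\epsilon>0$, there are $g'\ge g$ and smooth $u_a'$ with
$$|u_a'-u_a|\le D,\qquad |du_a'|_{g'}\le\epsilon,\qquad R(g',\mu)\ge R(g,\mu)-C_n/D^2 .$$

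**Theorem B.** Let $\alpha_1,\dots,\alpha_N$ be 1-forms with $|d\alpha_a|_g\le\delta$. If $g\succ V+C_n\delta^2/\epsilon^2$, there are $g'\ge g$ and $\alpha_a'\sim\alpha_a$ with $|\alpha'_a|_{g'}\le\epsilon$ and $g'\succ V$.

**Theorem C.** Let $X$ be oriented and $u:X\to S^n$ smooth and $\epsilon$-Lipschitz. If $R(g,\mu)\ge C_n\epsilon^2$ outside one fibre $u^{-1}(y)$, then $\deg u=0$.

It is essential that $C_n$ does not depend on $N$. Theorem B produces a metric in which short loops have images bounding little area. This extends the degree class to a Rips complex. Theorem A then produces a map contradicting Theorem C.

## 2. Stretching in one direction

For a vector field $U$ with $|U|<1$, define $g_U\ge g$ by $g_U^{-1}=g^{-1}-U\otimes U$. Put
$$m=|U|,\quad \nu=U/m,\quad W=e^w=(1-m^2)^{-1/2},\quad H=\operatorname{div}U .$$
Lengths in the direction $\nu$ are multiplied by $W$. We keep $\mu$ fixed, so $\phi$ becomes $\phi+w$.

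Let $\top$ denote restriction to $\nu^\perp$. Put $A=\nabla_\nu\nu$ and $\varkappa=(d\nu^\flat)^\top$, and let $II$ be the symmetric part of $(\nabla\nu)^\top$. We compute where $U\ne0$. The resulting estimates extend by continuity and are trivial in the interior of $\{U=0\}$.

The next identity generalizes the Schoen–Yau identity for Jang graphs.

**Lemma 2.1.**
$$\begin{aligned}R(g_U,\mu)-R(g,\mu)={}&m^2|II|^2+W^2(\nu m)^2+H^2+2U(H)\\&+2A(w)-|\nabla^\top w|^2-\tfrac12(W^2-1)|\varkappa|^2 .\end{aligned}\tag{2}$$

*Proof.* Recall Bochner's identity
$$\operatorname{div}(\nabla_YZ)=\operatorname{tr}(\nabla Y\nabla Z)+Y(\operatorname{div}Z)+\mathrm{Ric}_\mu(Y,Z).\tag{3}$$
Take an orthonormal frame with $[e_i,e_j]=c_{ij}^ke_k$ and $v_i=\operatorname{div}e_i$. Then
$$R=-\sum(2e_iv_i+v_i^2)-\tfrac14\sum(c_{ij}^k)^2-\tfrac12\sum c_{ij}^kc_{ik}^j .$$
For $\phi=0$ this follows by summing (3) over $Y=Z=e_i$ and using Koszul's formula. The weight adds $2\Delta_g\phi-|d\phi|^2$ to both sides.

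Take $e_1=\nu$ and $v=v_1$. The terms that change when $e_1$ is replaced by $e_1/W$ are
$$-(2\nu v+v^2)-|II|^2-|A|^2-\tfrac12|\varkappa|^2 .$$
The quantities $v,II,A,\varkappa$ become $(v-\nu w)/W$, $II/W$, $A-\nabla^\top w$ and $W\varkappa$. With $y=\nu w$, the first term increases by
$$m^2(2\nu v+v^2)+W^{-2}(2\nu y+4vy-3y^2).$$
Since $y=W^2m\,\nu m$ and $H=mv+\nu m$, this equals $W^2(\nu m)^2+H^2+2U(H)$. ∎

We also have
$$\operatorname{tr}(\nabla U\nabla U)=m^2|II|^2-\tfrac12m^2|\varkappa|^2+(\nu m)^2+2mA(m).\tag{4}$$
So for $m\le\frac12$, identities (2) and (3) give
$$\begin{aligned}R(g_U,\mu)-R(g,\mu)={}&\operatorname{div}\operatorname{div}(U\otimes U)-\mathrm{Ric}_\mu(U,U)\\&+m^2\,O\big(|dm|^2+|mA(m)|+m^2|\varkappa|^2\big).\end{aligned}\tag{5}$$

From now on the direction comes from a 1-form $\beta$. Write $t=|\beta|$, $\nu=\beta^\sharp/t$ and $\omega=d\beta$. Then
$$t\varkappa=\omega^\top,\qquad tA=\nabla^\top t+\iota_\nu\omega .\tag{6}$$

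**Lemma 2.2.** Let $m$ be smooth, odd and bounded, with $m'>0$. Let $b$ be smooth and even, with $\inf b>0$. Let $z(x,\psi)$ be smooth on $X\times I$, where $I$ is an open interval. Assume $z_\psi>0$ and that $z$ tends uniformly to $-\infty$ and $+\infty$ at the ends of $I$. Then for every 1-form $\alpha$ there is a smooth $\psi:X\to I$ with
$$\operatorname{div}(m(t)\nu)=b(t)\,z(x,\psi),\qquad \beta=\alpha+d\psi .$$

*Proof.* Use the continuity method, deforming the data linearly to $\alpha=0$ and $z=z(x_0,\psi)$, for which a constant is a solution. The linearization is invertible because $bz_\psi>0$. At the extrema of $\psi$, the maximum principle confines $\psi$ to a compact subset of $I$.

For the gradient bound put $Z=m\nu$, so that
$$\nabla_\nu Z=m'(\nu t)\nu+\tfrac mt(\nabla^\top t+\iota_\nu\omega).$$
At a maximum of $t$ with $t\ge1$, identity (3) gives
$$\nu(\operatorname{div}Z)\le m(C+C|\nabla\nu|-|\nabla\nu|^2)\le C.$$
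The left side equals $b\,\nu(z)\ge b(ct-C)$ there. Hence $t$ is bounded in terms of the data, and the equation is uniformly elliptic. The Ladyzhenskaya–Ural'tseva gradient Hölder estimate and Schauder theory finish the proof. ∎

**A threshold profile.** Fix a smooth convex $W_0$ on $[0,\infty)$ equal to $1$ on $[0,1]$ and to $t/2$ on $[3,\infty)$. For $0<\epsilon\le1$ set
$$W=(W_0^2+\epsilon^2t^2)^{1/2},\qquad m=(1-W^{-2})^{1/2},\qquad b=(m^2+\epsilon^2)^{1/2},\tag{7}$$
and let $U=m(t)\nu$. Then $|\beta|_{g_U}=t/W\le2$, and $p=tW'/W$ lies in $[0,1]$. Moreover:

- for $t\le1$, we have $m\le\epsilon$, $b\le2\epsilon$ and $p\le\epsilon^2t^2$;
- for $t\ge1$, we have $b\le2m$, $W\le2t$ and $p\le Cm$.

The last bound uses $W_0'\le C\sqrt{W_0-1}$.

**Lemma 2.3.** If $\operatorname{div}U=bz$ and $\varsigma=m^2/b^2$, then
$$R(g_U,\mu)-R(g,\mu)\ge\tfrac1n\big(U(\phi)+(1+\varsigma)bz\big)^2+2b\,U(z)-Cb|\omega|^2 .\tag{8}$$

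*Proof.* By (6) and $0\le p\le1$, the second line of (2) is at least $-(p+W^2-1)|\omega|^2/t^2\ge-Cb|\omega|^2$. Since $U(b)=\varsigma b\,\nu m$, the first line is at least
$$m^2|II|^2+(\nu m+\varsigma bz)^2+2bU(z).$$
Apply Cauchy–Schwarz, using $m\operatorname{tr}II+\nu m=\operatorname{div}_gU=U(\phi)+bz$. ∎

## 3. Proof of Theorem A

Constants here depend only on $n$. It suffices to prove the following halving statement.

> If $|du_a|_g\le4$, one can achieve $|du_a'|_{g'}\le2$ and $|u_a'-u_a|<1$ while decreasing $R$ by at most $C$.

Indeed, rescale and apply it repeatedly, with Lipschitz bounds $2^{-j}$ and displacements $\frac13(\frac23)^jD$. The losses sum to at most $CD^{-2}\sum(3/4)^{2j}$.

**Step 1: the weight.** Apply Lemma 2.2 with $m=t/\sqrt{1+t^2}$, $b=1$, $\alpha=0$ and $z=\psi-\phi$. Call the solution $\bar\phi$, and put $g_0=g_U$. Then $|d\bar\phi|_{g_0}\le1$. As in Lemma 2.3,
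$$R(g_0,\mu)-R(g,\mu)\ge\tfrac1n(U(\phi)+z)^2+z^2+2mt-2U(\phi)\ge-n+z^2+2z+2mt .$$
Here $mt=2\sinh w\ge w^2$. For the metrics $g_a$ constructed below, put $y_a=\log(dV_{g_a}/d\mu)-\bar\phi$. Since $y_0=w-z$,
$$R(g_0,\mu)\ge R(g,\mu)-C+y_0^2/4.\tag{9}$$

**Step 2: one function.** Define
$$\Phi(y)=\sqrt{(1000n)^2+y^2},\qquad z(y,\psi)=\Phi^{1/2}\psi+(\Phi-y)\frac{\psi}{(1-\psi^2)^{13}},\qquad|\psi|<1 .$$
Let $Z$ be the absolute value of the last summand. We have $\partial_y(\Phi-y)=-(\Phi-y)/\Phi$ and $\Phi^{-1}\le\Phi-y\le2\Phi$. Therefore
$$-zz_y\ge\frac{Z^2}\Phi-\frac12,\qquad z_y^2\le\frac{2Z^2}{\Phi^2}+\frac1{2\Phi},\qquad \Phi^{1/2}\le z_\psi\le C(\Phi+\Phi^{1/13}Z^{14/13}).$$
Young's inequality gives
$$32z_\psi\le Z^2/\Phi+C\Phi^{4/3}.\tag{10}$$

Given $g_{a-1}$, apply Lemma 2.2 with the profile (7), $\epsilon=N^{-1/2}$, $\alpha=du_a$ and $z(y_{a-1},\psi)$. Set $u_a'=u_a+\psi$ and $g_a=(g_{a-1})_U$. Then $|du_a'|\le2$ in $g_a$ and in every larger metric.

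Let $\varrho=|\nu|_{g_0}\le1$. We have
$$U(z)\ge mz_\psi(t-4\varrho)+z_y\big(U(\phi)-U(\bar\phi)\big),\qquad |U(\bar\phi)|\le b.$$
Completing the square in (8), the change in $R$ is at least
$$b^2\big[-2(1+\varsigma)zz_y-(n+1)z_y^2-1\big]+2bmz_\psi(t-4\varrho),$$
and the bracket is at least $Z^2/\Phi-4$.

If $t\le1$, then (10) bounds this below by $-C\epsilon^2\Phi^{4/3}$, and $w\le\epsilon^2$. If $t\ge1$, then $t-4\varrho\ge t/2-8\varrho^2$, so (10) gives the lower bound
$$\tfrac12m^2t\,\Phi^{1/2}-Cm^2\varrho^2\Phi^{4/3}.$$
In this case $m^2t\ge\sinh w\ge cw\sqrt{1+w}$. Since $y_a=y_{a-1}+w$, both cases give
$$R(g_a,\mu)-R(g_{a-1},\mu)\ge c\int_{y_{a-1}}^{y_a}\Phi^{1/2}dy-C\Phi(y_{a-1})^{4/3}\big(|U_a|_{g_0}^2+N^{-1}\big).$$

**Step 3: summation.** Contracting $g_0^{-1}-g_N^{-1}=\sum U_a\otimes U_a$ with $g_0$ gives $\sum|U_a|^2_{g_0}\le n$. At a given point let $\Phi_*=\max_a\Phi(y_a)$. Then
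$$\Phi_*^{3/2}\le\Phi(y_0)^{3/2}+\tfrac32\int_{y_0}^{y_N}\Phi^{1/2}dy .$$
Together with (9), this yields
$$R(g_N,\mu)-R(g,\mu)\ge c\Phi_*^{3/2}-C\Phi_*^{4/3}-C\ge-C' .\qquad∎$$

## 4. Proof of Theorem B

For forms that are not closed, the error $Cb|\omega|^2$ in (8) is only linear in $m$, so the summation above fails. Instead we show that either a further stretch improves the curvature, or Bakry–Émery type estimates hold up to small $L^1$ errors. Those estimates control all the forms at once.

### 4.1 Almost maximal sequences

Fix a metric $g_0$ and a smooth function $\tau\ge0$. For $g\ge g_0$ and a weight $\rho$ of mass one, put
$$\bar R(g)=R(g,\rho)-\tau\operatorname{tr}_gg_0.$$
Integrals are taken against $\rho$. For $0<K\le1$ and a continuous function $G$, define
$$E(g',G)=\inf_{\chi\ge0,\ \int\chi^2=1}\int\big(4|d\chi|_{g'}^2+G\chi^2+K\chi^2\log\chi^2\big).$$

We consider sequences $(g_j,\rho_j,K_j,\theta_j)$ with $\theta_j>0$ and $\theta_j/K_j\to0$, and drop the index. In §§4.1–4.2, constants may depend on fixed data, but never on $j$. A sequence is *almost maximal* if
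$$\sup_{g\le g'\le(1+\theta)g}E\big(g',\bar R(g')-\bar R(g)\big)\le o(\theta).$$
A sequence of functions $q$ is *controlled* if $\int|q|\chi^2\le C\int(\chi^2+|d\chi|^2)$ for all $\chi$. If $\eta$ and $\Delta\eta$ are uniformly bounded, integration by parts shows that $|d\eta|^2$ is controlled.

**Lemma 4.1.** Let $g\le g'\le2g$ and $G\ge c\theta(Q+q+\operatorname{div}Y)$ with $c>0$. Assume $Q\ge0$ and $|Y|^2\le CQ+q'$, with $q,q'$ controlled. If $E(g',G)\le o(\theta)$, there are $\chi\ge0$ with
$$\|\chi-1\|_{H^1}\to0,\qquad \tfrac12\int Q\chi^2+\int q\le o(1).$$

*Proof.* Take a near-minimizer $\chi$. Since $|c\theta\int\chi^2\operatorname{div}Y|\le\int|d\chi|^2+c^2\theta^2\int|Y|^2\chi^2$, we get
$$\int|d\chi|^2+K\int\chi^2\log\chi^2+c\theta\int(\tfrac12Q+q-c\theta q')\chi^2\le o(\theta).$$
Also $\int\chi^2\log\chi^2\ge\|\chi-1\|_2^2$. As $q$ and $q'$ are controlled, $\|\chi-1\|_{H^1}^2\le C\theta/K\to0$. Cauchy–Schwarz then gives $\int|q||\chi^2-1|\to0$. Divide the displayed inequality by $c\theta$. ∎

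For the rest of §4.1 the sequence is almost maximal. Let $J_s=(1-s\Delta)^{-1}$, a self-adjoint Markov operator.

**Lemma 4.2.** Fix $s>0$. Let $\alpha$ be a sequence of 1-forms with $|\alpha|^2$ controlled and $|\omega|\le1$, where $\omega=d\alpha$. Let $\beta=\alpha+du$ solve $\operatorname{div}\beta=u/s$.

(i) There are forms $\beta_L\sim\alpha$ such that $|\beta_L|$ is controlled for each fixed $L$, and $\lim_{L\to\infty}\limsup_j\|\beta_L-\beta\|_1=0$.

(ii) Fix a smooth even convex $\Theta$ with $\Theta',\Theta'',\Theta'''$ bounded. For any sequence of smooth functions $0\le\sigma\le1$, with $\eta=J_s\sigma$,
$$\begin{aligned}\int\sigma\Theta(t)\le{}&\int\eta\Big[\Theta(t)+\Theta'(t)\big(\alpha(\nu)-s\tau t|\nu|_{g_0}^2-t\big)\Big]\\&+s\int\Big[\Theta'|\omega||d\eta|+\eta\big(\Theta''+\Theta'/t\big)|\omega|^2\Big]+o(1).\end{aligned}$$

*Proof.* **A capped equation.** Take $L\ge1$. Choose $m$ as in Lemma 2.2, concave on $[0,\infty)$, equal to $t$ on $[0,L]$, and bounded by $2L$. Solve
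$$v:=\operatorname{div}Z=u_L/s,\qquad Z=m(t)\nu,\qquad\beta_L=\alpha+du_L .$$
Until the last paragraph, $t$ and $\nu$ refer to $\beta_L$. Testing with $u_L$ gives $\int m^2\le\int mt\le\|\alpha\|_2^2$. Likewise $\|\beta\|_2\le\|\alpha\|_2$. Testing with $\chi^2u_L$ and using $|Z|\le2L$ shows that $mt$ and $v^2$ are controlled. Hence so is $t$.

Put $\mathcal D=\operatorname{tr}(\nabla Z\nabla Z)+2|\omega|^2$. By (4), (6) and $m'\le m/t\le1$,
$$|dm|^2+|\omega|^2\le\mathcal D,\qquad |mA(m)|\le2\mathcal D,\qquad m^2|\varkappa|^2\le\mathcal D .$$
On $\{t\le L\}$ we have $\mathcal D=|\nabla\beta_L|^2+|\omega|^2$.

**A test stretch.** Fix a small $\epsilon>0$. Let $0\le\varpi\le1$ be an even, compactly supported cutoff, equal to $1$ on $[0,1/\epsilon]$, with $|\varpi'|\le\epsilon^2$. Take $L$ beyond its support. Define $\Theta_\epsilon$ by $\Theta_\epsilon(0)=\Theta(0)$ and $\Theta_\epsilon'=\varpi\Theta'$. Put
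$$F=\Theta_\epsilon'/t,\qquad k=\eta F+\epsilon,\qquad U=\sqrt{c\theta k}\,Z,$$
with $c>0$ a constant for which $|U|^2\le\theta/2$. Then $g_U\le(1+\theta)g$.

The error term in (5) is $O(\theta^2)(\mathcal D+|d\eta|^2)$, because $k$ is constant on $\{t\ge L\}$. By (3), the main term of $(\bar R(g_U)-\bar R(g))/c\theta$ is
$$\operatorname{div}\big((Z(k)+kv)Z\big)+(\nabla_ZZ)(k)+k\big(\operatorname{tr}(\nabla Z\nabla Z)+Z(v)+\tau|Z|_{g_0}^2\big).\tag{11}$$
Here $Z(v)=m(t-\alpha(\nu))/s\ge-|\alpha|^2/s$.

On the support of $F$, write $\xi=\iota_\nu\omega$. There $\nabla_ZZ=t(dt+\xi)^\sharp$, and so
$$\begin{aligned}(\nabla_ZZ)(\eta F)+\eta F\operatorname{tr}(\nabla Z\nabla Z)={}&\Theta_\epsilon'\langle dt+\xi,d\eta\rangle+\eta\Theta_\epsilon''\langle dt+\xi,dt\rangle\\&+\eta F\big(|\nabla\beta_L|^2-\langle dt+\xi,dt\rangle-|\omega|^2\big).\end{aligned}$$
We use four facts:

- $|\nabla\beta_L|^2\ge|dt|^2+|\nabla^\top t+\xi|^2\ge\langle dt+\xi,dt\rangle$;
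- $\langle dt+\xi,dt\rangle\ge-|\omega|^2$;
- $\Theta_\epsilon''=\varpi\Theta''+O(\epsilon^2)$;
- $\Theta_\epsilon'\langle dt,d\eta\rangle=\operatorname{div}(\Theta_\epsilon\nabla\eta)-\Theta_\epsilon\Delta\eta$.

For small $\epsilon$ and large $j$, they give
$$\bar R(g_U)-\bar R(g)\ge c\theta\big(\tfrac\epsilon2\mathcal D+q+\operatorname{div}Y\big),$$
where $|Y|^2\le C(\mathcal D+|d\eta|^2+v^2)$ and
$$\begin{aligned}q={}&-\Theta_\epsilon\Delta\eta+\eta\Theta_\epsilon'\Big(\frac{t-\alpha(\nu)}s+\tau t|\nu|_{g_0}^2\Big)-\Theta'|\omega||d\eta|\\&-\eta(\Theta''+\Theta'/t)|\omega|^2-\epsilon(2+|\alpha|^2/s)-C\theta|d\eta|^2 .\end{aligned}$$
This $q$ is controlled, so Lemma 4.1 applies.

**Proof of (i).** The same computation with $k\equiv1$ gives $\chi\to1$ in $H^1$ with $\limsup_j\int\mathcal D\chi^2\le C$, where $C$ is independent of $L$. The function $\zeta=\min(\chi,1)(1-m/L)_+$ therefore satisfies
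$$\|1-\zeta\|_{H^1}\le C/L+o(1).$$
On its support, $Z=\beta_L^\sharp$. Put $y=u_L-u$, and test $\operatorname{div}(Z-\beta^\sharp)=y/s$ with $\zeta\arctan y$:
$$\int\zeta\Big(\frac{y\arctan y}{s}+\frac{|dy|^2}{1+y^2}\Big)\le C/L+o(1).$$
Hence $dy=\beta_L-\beta\to0$ in measure as $j\to\infty$ and then $L\to\infty$. The bound $\int mt\le C$ gives $\int_{t>T}t\le C/\min(T,L)$. Since $\beta$ is bounded in $L^2$, the convergence holds in $L^1$.

**Proof of (ii).** We have $\int q\le o(1)$. For fixed $\epsilon$, $q$ consists of bounded uniformly continuous functions of $\beta_L$ multiplied by $L^2$-bounded functions, plus terms independent of $\beta_L$. So (i) lets us replace $\beta_L$ by $\beta$. Now let $\epsilon\to0$, using the $L^2$ bounds on $\alpha$ and $\beta$, and substitute $-s\Delta\eta=\sigma-\eta$. ∎

**Lemma 4.3.** For fixed $N$ and $s$, and any sequence of smooth partitions of unity $\sigma_1,\dots,\sigma_N$,
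$$\Big\|\Big(\sum_a|dJ_s\sigma_a|-3n/\sqrt s\Big)_+\Big\|_1\to0 .$$

*Proof.* Let $0\le f\le1$ and $\alpha=dJ_sf$. From $(1-s\Delta)(J_sf)^2\le1-2s|\alpha|^2$ we get $J_s|\alpha|\le(2s)^{-1/2}$. In Lemma 4.2 we have $\omega=0$ and $\beta=dJ_s^2f$. Take $\Theta=\sqrt{c^2+t^2}$. By convexity, the first bracket in (ii) is at most $c+|\alpha|$. As $c$ and $\sigma$ are arbitrary,
$$\big\|(|dJ_s^2f|-(2s)^{-1/2})_+\big\|_1\to0 .$$
Now $sJ_s=\int_0^sJ_r^2\,dr$ and $\|dJ_r^2f\|_2\le r^{-1/2}$. Dominated convergence gives $\|(|dJ_sf|-\sqrt{2/s})_+\|_1\to0$.

Apply this to the $2^N$ functions $\sum_{a\in S}\sigma_a$. Finally, any vectors $v_a\in\mathbb R^n$ satisfy $\sum_a|v_a|\le2n\max_S|\sum_{a\in S}v_a|$. ∎

### 4.2 Gaining curvature where the forms are large

**Proposition 4.4.** Let $\vartheta,P,\kappa\ge1$ and $\gamma>0$, and let $\ell\ge0$ be smooth. Suppose $|d\alpha_a|_{g_0}\le1$, $|\alpha_a|_{g_0}\le\max(\vartheta,\ell)$, and
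$$g_0\succ V+65n^2\sqrt\kappa P\ell+10\kappa e^{-P\gamma}.$$
Then there are $g\ge g_0$ and $\alpha_a'\sim\alpha_a$ with
$$g\succ V+\kappa\max_a(|\alpha_a'|_g-\vartheta-\gamma)_+ .$$

*Proof.* Set
$$s=(8nP)^{-2},\quad\tau=\sqrt\kappa P\ell,\quad r=16n^2P\ell/\sqrt\kappa,\quad p=2r+5e^{-P\gamma}.$$
The hypothesis gives $g_0\succ V+n\tau+2\kappa p$. For forms $\beta_a\sim\alpha_a$, write $q=\max_a(|\beta_a|_g-\vartheta-\gamma)_+$.

**Step 1.** *Along an almost maximal sequence, there are $\beta_a$ with $q$ controlled and $\liminf\int(p-q)>0$.*

Apply Lemma 4.2 to each $\alpha_a$, with
$$\Theta(t)=P^{-1}\log\big(1+2e^{-P(\vartheta+\gamma)}\cosh Pt\big).$$
For $t\ge0$ this function satisfies
$$\Theta\ge(t-\vartheta-\gamma)_+,\quad \Theta'\le\min(1,t,P\Theta),\quad\Theta''+\Theta'/t\le2P^2\Theta,\quad\Theta(\vartheta)\le2e^{-P\gamma}.$$
Since $4s\tau r=\ell^2$, we have $\alpha_a(\nu)-s\tau t|\nu|_{g_0}^2\le\vartheta+r/t$. So the first bracket in (ii) is at most $\Theta(\vartheta)+r$.

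Let $\Theta_*=\max_a\Theta(|\beta_a|)$. Choose a partition of unity with $\sum\sigma_a\Theta(|\beta_a|)\ge\Theta_*-o(1)$. Summing (ii) over $a$ and using Lemma 4.3 gives
$$\int\Theta_*\le2e^{-P\gamma}+\int r+(3nP\sqrt s+2P^2s)\int\Theta_*+o(1).$$
The coefficient in parentheses is below $\frac12$. Hence $\int\Theta_*\le\int p-e^{-P\gamma}+o(1)$. Replace the $\beta_a$ by the forms from (i), with $L$ large and fixed.

**Step 2.** *There is $\Lambda$ such that, for all $g\ge g_0$, all $\rho$, all $K\le1$ and all $0<h\le K/\Lambda^2$, there are $\beta_a\sim\alpha_a$ and $g\le g'\le(1+\Lambda h)g$ with*
$$E(g',G)\ge0,\qquad G=\bar R(g')-\bar R(g)+h(p-q).$$

Otherwise take counterexamples with $\Lambda\to\infty$, and put $\theta=\Lambda h$. The choice $\beta_a=\alpha_a$ makes $q$ bounded, so its failure shows that the sequence is almost maximal. Now take $g'=g$ and the forms of Step 1. Their failure, together with Lemma 4.1 for $h$ in place of $\theta$, gives $\int(p-q)\le o(1)$. This is a contradiction.

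**Step 3: iteration.** For smooth $G$, the equation $-4\Delta\chi+G\chi+K\chi\log\chi^2=0$ on $(X,g',\rho)$ has a positive solution, because small and large constants are sub- and supersolutions. After normalizing $\int\chi^2=1$, the right side becomes $E'\chi$, with $E'\ge E(g',G)$. By (1), passing from $(g,\rho)$ to $(g',\chi^2\rho)$ increases
$$\bar R+K\log(\rho/\rho_0)$$
pointwise by at least $h(q-p)$. Our $G$ is only continuous, and smoothing it introduces an arbitrarily small error.

Start from $(g_0,\rho_0)$ with $\bar R>V+2\kappa p+c_0$ for some $c_0>0$. Perform $k$ steps with $h=2\kappa/k\le K/\Lambda^2$. Let $\alpha'_a$ be the average of the $k$ forms $\beta_a$ used, and put $q'=\max_a(|\alpha_a'|_g-\vartheta-\gamma)_+$. By convexity, the final pair satisfies
$$R(g,\rho)+K\log(\rho/\rho_0)>V+c_0+2\kappa q',\qquad g_0\le g\le e^{2\kappa\Lambda}g_0 .$$
The bound on $g$ is independent of $K$.

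**Step 4: removing the logarithm.** The function $y=K\log(1+\rho/\rho_0)$ has $L^n(dV_g)$-norm $O(K)$. Let $\bar y$ be its mean, and solve $-\Delta_g\chi=(n-2)(y-\bar y)$ with $\min\chi=1$. The De Giorgi–Moser estimate for uniformly elliptic equations in divergence form gives $\chi=1+O(K)$. With $\lambda=\chi^{4/(n-2)}\ge1$, formula (1) gives
$$\lambda R(\lambda g,\lambda\rho)\ge R(g,\rho)+y-4\bar y>V+c_0-O(K)+2\kappa q' .$$
For small $K$, the metric $\lambda g$ has the required property. ∎

### 4.3 Conclusion

Constants again depend only on $n$. We prove a halving statement.

> If $|\alpha_a|\le16$, $|d\alpha_a|\le1$ and $g\succ V+C$, one can achieve $|\alpha_a'|_{g'}\le8$ and $g'\succ V$.

By scaling, halving a bound $B$ when $|d\alpha_a|\le\delta$ costs $C\delta^2/B^2$. Summing over dyadic $B\ge\epsilon$ then proves Theorem B.

Put $\vartheta_i=2-2^{-i}$, $\gamma_i=2^{-i-2}$ and $\kappa_i=(5200n^2)^2\,100^i$. Suppose the current metric and forms satisfy
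$$g\succ V_i+\kappa_iq_i,\qquad q_i=\max_a(|\alpha_a|-\vartheta_i)_+ .$$
For $i=0$, arranging this costs at most $15\kappa_0$. Apply Proposition 4.4 with $\vartheta=\vartheta_i+\gamma_i$, $\gamma=\gamma_i$, $P=4^i$, $\kappa=\kappa_{i+1}$, and $\ell$ slightly larger than $2q_i/\gamma_i$. This is allowed because $130n^2\sqrt{\kappa_{i+1}}\,4^i/\gamma_i\le\kappa_i$. We reach stage $i+1$ with
$$V_{i+1}=V_i-10\kappa_{i+1}e^{-2^{i-2}}.$$
These losses are summable. So at total cost $C$ we may assume
$$R(g,\mu)>V+C'+N^2q,\qquad q=\max_a(|\alpha_a|-2)_+,$$
with any prescribed dimensional constant $C'$.

Now treat the forms $\alpha_a/4$ one after another, using Lemma 2.2 with the profile (7), $\epsilon=1/N$ and $z=N\psi$. By (8), each stretch changes $R$ by at least
$$2Nbm(t-\tfrac12)-Nq-Cb\ge-Nq-C/N .$$
For $t\ge1$ this follows from $Nm^2-Cm\ge-C/N$. For $t\le1$ it follows from $m,b\le2/N$. The total loss is at most $N^2q+C$, and each resulting form has norm at most $2$. Multiplying the forms by $4$ finishes the proof. ∎

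## 5. Proof of Theorem C

We use Schoen–Yau descent with Gromov's $\mu$-bubbles. The treatment of singular sets by superharmonic functions adapts ideas of Bi–Hao–He–Shi–Zhu and Brendle–Wang, combined with the shielding of Lesourd–Unger–Yau.

A *$(k,a)$-slice* consists of the following data.

1. An oriented $k$-dimensional submanifold $\Sigma$ of a Euclidean space, without boundary, of finite volume and bounded mean curvature vector. The sets $\bar\Sigma$ and $S=\bar\Sigma\setminus\Sigma$ are compact. We require $S=\emptyset$ if $k\le6$, and $\mathcal H^{k-5}(S)=0$ otherwise.
2. A weight $\mu$ with $|d\phi|$ bounded, and a smooth function $\ell$ between two positive constants with $|d\ell|\le\ell^2$.
3. A Lipschitz map $u:\bar\Sigma\to S^k$, smooth on $\Sigma$, with $|du|\le\ell$, such that the current $u_*[\Sigma]$ is a nonzero multiple of $[S^k]$.
4. A smooth $\varphi>0$ with $R(\Sigma,\mu)-2\Delta\varphi/\varphi\ge a^2\ell^2$.

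There is no $(1,a)$-slice with $a>0$. Indeed, item 4 would give $\int(2|d\chi|^2+R\chi^2)d\mu>0$, while $\chi=e^{\phi/2}$ gives the value $-\frac12\int\phi'^2ds$.

We show that a $(k,a)$-slice with $k\ge2$ and $a\ge14$ yields a $(k-1,a/4)$-slice. The theorem follows by starting from an isometric embedding of $X$, with $\ell=\epsilon$ and $\varphi=1$. Item 4 will not be used on $u^{-1}(y)$.

**The prescribed curvature.** Choose $y$ with $\pm y\notin u(S)$, using the given $y$ in the first step. Remove two small equal caps about $\pm y$ whose closures miss $u(S)$ and whose boundaries are transverse to $u$. On the preimage of the remaining band, let $\theta\in[0,\pi]$ be the affinely rescaled distance from $u$ to $y$. Then $|d\theta|\le2\ell$.

Put $\zeta_0=a\ell\cot\theta$ and $\ell'=3\ell/\sin\theta$. Let $u'$ be the projection of $u$ to the equator. Then $|du'|\le\ell'$, $|d\ell'|\le\ell'^2$, and
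$$a^2\ell^2+\zeta_0^2-2|d\zeta_0|\ge(a^2-6a)\ell'^2/9 .\tag{12}$$

**Shielding $S$.** If $S=\emptyset$, take $w=1$ and $\varrho=h=0$ below. Otherwise cover $S$ by finitely many open balls $B(p_i,r_i)$, with $p_i\in S$ and $\sum r_i^{k-5}$ small. With $d_i=|x-p_i|$, put
$$w=1+\sum_ir_i^{k-5}d_i^{3-k}.$$
Items 1 and 2 give $-\Delta d_i^{3-k}\ge(k-3)d_i^{1-k}(1-Cd_i)$. Separating the terms with $d_i$ above and below a fixed small radius $r$ gives
$$-\Delta w\ge r^{-2}(w-1)-o(1)\qquad\text{as }\textstyle\sum r_i^{k-5}\to0.$$
So for any $\Lambda$ we can arrange that $-\Delta w/w\ge-\ell^2$ everywhere and $-\Delta w/w\ge\Lambda$ on $\{w\ge2\}$. We can also arrange that this set lies arbitrarily close to $S$.

For $\mu'=\varphi w^{1/2}\mu$, formula (1) gives
$$R(\Sigma,\mu')\ge a^2\ell^2-\Delta w/w+\tfrac12|d\log w|^2 .\tag{13}$$

On $B(p_i,2r_i)$ we have $r_i^{-1}\le Cw^{1/2}$. Smoothing $\max_i(2-d_i/r_i)_+$ therefore gives a function $\varrho\ge0$ supported in $\{w\ge3\}$, with $\varrho>1$ near $S$ and $|d\varrho|\le w^{2/3}/100$. We may take $1$ to be a regular value. On $\{\varrho<1\}$ put
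$$h=\varpi(w)\,w^{2/3}/(1-\varrho),$$
where $\varpi$ is a fixed cutoff, equal to $0$ below $2$ and to $1$ above $3$. Where $w\ge3$, we have $2|dh|\le\frac43h|d\log w|+h^2/50$. Hence everywhere
$$2|dh|\le\tfrac12|d\log w|^2+\tfrac{11}{12}h^2+C\,1_{\{w\ge2\}} .$$
The function $\zeta_0$ is bounded near $S$, independently of the cover. So for large $\Lambda$, (12) and (13) show that $\zeta=\zeta_0+h$ satisfies
$$R(\Sigma,\mu')+\zeta^2-2|d\zeta|\ge(a^2-6a-1)\ell'^2/9\ge(a/4)^2\ell'^2 .\tag{14}$$

**Descent.** The part $Y$ of the band's preimage where $\varrho\le1$ is a smooth compact manifold with boundary. The function $\zeta$ tends to $-\infty$ at $\{\theta=\pi\}$ and to $+\infty$ at the rest of $\partial Y$.

Standard $\mu$-bubble theory gives a minimizer of weighted perimeter minus $\int\zeta\,d\mu'$, renormalized by a reference set, that separates these two parts of $\partial Y$. Its boundary is compact in the interior of $Y$. It is smooth outside a closed set of dimension at most $k-8$, which is empty if $k\le7$. The regular part $\Sigma'$ has weighted mean curvature $\zeta$ and satisfies
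$$\int_{\Sigma'}|d\chi|^2\ge\int_{\Sigma'}\big(|II|^2+\mathrm{Ric}_{\mu'}(\nu,\nu)+\nu\zeta\big)\chi^2,\qquad\chi\in C_c^\infty(\Sigma').$$
The weighted Gauss equation reads
$$R(\Sigma',\mu')=R(\Sigma,\mu')-2\mathrm{Ric}_{\mu'}(\nu,\nu)+\zeta^2-|II|^2.$$
With (14), it shows that $-2\Delta+R(\Sigma',\mu')-(a/4)^2\ell'^2\ge0$ on $\Sigma'$. A nonnegative Schrödinger operator has a positive supersolution (Fischer-Colbrie–Schoen), which gives item 4.

Finally, $\Sigma'$ is homologous in $Y$ to $\{\theta=\pi\}$, on which $u'$ has nonzero degree. This gives item 3. Items 1 and 2 follow from the regularity just quoted and compactness. ∎

## 6. Proof of Theorem 1

Triangulate $(X,g)$ smoothly, with simplices of diameter less than $1$. The *Rips complex* $\mathcal K\supset X$ at scale $r\ge1$ has the same vertices, and one simplex for each vertex set of diameter at most $r$. For a closed set $B\subset X$, let $\mathcal K_B$ be the subcomplex spanned by the vertices within distance $r$ of $B$.

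**Proposition 6.1.** There is $r=r_n$ such that, if $X$ is oriented and $R(g,\mu)\ge1$ outside $B$, then $[X]=0$ in $H_n(\mathcal K,\mathcal K_B;\mathbb R)$.

*Proof.* Suppose not, and first let $n$ be odd. By Serre's theorem, every integral cohomology class of odd degree $n$ on a finite complex has a nonzero multiple pulled back from $S^n$. So there is a Lipschitz map $\Psi:(\mathcal K,\mathcal K_B)\to(S^n,y)$ of nonzero degree on $X$.

For each vertex $x_a$, choose a smooth 1-Lipschitz $u_a$ within $1$ of $\operatorname{dist}(\cdot,x_a)$. Apply Theorem A with $C_n/D^2=\frac12$. The functions $(D+3-u_a')_+$ have sum at least $1$ and vanish outside $B_g(x_a,2D+4)$.

Take $r=4D+8$. After normalization, these functions define a map $\pi:(X,B)\to(\mathcal K,\mathcal K_B)$, linearly homotopic to the inclusion. The map $\Psi\circ\pi$ is $C\epsilon$-Lipschitz for $g'$, with $C$ independent of $\epsilon$. Smooth it and compose with a fixed degree-one map collapsing a cap about $y$. For small $\epsilon$ this contradicts Theorem C.

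For even $n$, apply Serre's theorem to $(\mathcal K\times S^1,\mathcal K_B\times S^1)$, and use $\pi\times\mathrm{id}$ with a sufficiently long circle. ∎

### Intersection cochains

We use a cochain filling argument in the style of Gromov's work on topological overlap. Let $\mathcal C^q$ be the group of integrable integer-valued functions on $(S^n)^{q+1}$. Give it the $L^1$ norm for the uniform probability measure and the usual alternating coboundary $\partial^*$. Two facts are immediate.

- A cocycle $a\in\mathcal C^q$ with $q\ge1$ has a primitive of norm at most $\|a\|$, namely $a(y_0,\cdot)$ for a suitable $y_0$.
- A cocycle in $\mathcal C^0$ is a constant integer, so it vanishes if its norm is less than $1$.

For a smooth $p$-chain $c$ in $S^n$, let $I(c)\in\mathcal C^{n-p}$ be its intersection number with the geodesic simplex $[y_0,\dots,y_{n-p}]$. With suitable signs, $I(\partial c)=\partial^*I(c)$. Crofton's formula gives $\|I(c)\|\le C_n\mathrm{Vol}_p(c)$.

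For a loop $\gamma$ in $S^n$, put $\mathbb F(\gamma)=\sup\{\int_\gamma\beta:\ \|d\beta\|_\infty\le1\}$.

**Lemma 6.2.** $\|I(\gamma)\|\le C_n\mathbb F(\gamma)$.

*Proof.* Let $\Omega\subset(S^n)^n$ be the set of linearly independent tuples, and take $\varphi\in C_c^\infty(\Omega)$ with $|\varphi|\le1$. The map $\Omega\times\Delta^{n-1}\to S^n$ parametrizing the geodesic simplices is rotation equivariant, hence a fibre bundle. Fibre integration of $\varphi\,dy$ gives a smooth 1-form $\beta$ with $\int_c\beta=\int\varphi\,I(c)$ for all 1-chains $c$. For a 2-simplex $\sigma$,
$$\Big|\int_\sigma d\beta\Big|\le\|\partial^*I(\sigma)\|\le C_n\mathrm{Area}(\sigma).$$
So $|d\beta|\le C_n$. Take the supremum over $\varphi$. ∎

### The proof

Let $|\Lambda^2df|\le\delta$ and $l_n=2r+1$, where $r=r_n$.

If $\partial M=\emptyset$, put $X=M$ and $B=\emptyset$. Otherwise let $X$ be the double of $M$, with any smooth extension of $g$, and let $B$ be the second half. Extend $f$ smoothly so that $B$ maps into a tree joining the finitely many values of $f|_{\partial M}$. This changes neither the degree nor the area bound.

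**Short loops.** Loops in $S^n$ of length at most $3r\operatorname{Lip}(f)$ form a totally bounded set for $\mathbb F$. This follows from Arzelà–Ascoli, since uniformly close loops of bounded length cobound a small annulus. So there are finitely many forms $\beta_a$ with $|d\beta_a|\le1$ such that all these loops satisfy
$$\mathbb F(\gamma)\le\delta+\max_a\int_\gamma\beta_a .$$
Apply Theorem B to the forms $f^*\beta_a$. We obtain $g'\ge g$, a weight with $R(g',\mu)\ge1$ outside $B$, and forms $\alpha_a'\sim f^*\beta_a$ with $|\alpha_a'|_{g'}\le C_n\delta$. By Lemma 6.2,
$$\|I(f\circ\gamma)\|\le C_n\delta\quad\text{for every loop $\gamma$ of $g'$-length at most }3r.\tag{15}$$

**Extending the degree class.** Form the Rips complex of $(X,g')$. Choose the triangulation so fine that its edges have length less than $1$ and $\|I(f\sigma)\|\le\delta$ for its simplices of dimension at least $2$.

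We define $a(\sigma)\in\mathcal C^{n-p}$ for the $p$-simplices of $\mathcal K$ with $1\le p\le n$. For simplices of $X$, put $a(\sigma)=I(f\sigma)$. Use the same formula for the remaining edges, realized as minimizing geodesics.

For each remaining simplex, in order of increasing dimension $p\ge2$, the element $a(\partial\sigma)$ is a cocycle of norm at most $C_n\delta$. This holds by (15) for $p=2$ and by induction afterwards. Choose $a(\sigma)$ with
$$\partial^*a(\sigma)=a(\partial\sigma),\qquad\|a(\sigma)\|\le\|a(\partial\sigma)\| .$$
For an $(n+1)$-simplex, $a(\partial\sigma)$ is a cocycle in $\mathcal C^0$ of norm at most $C_n\delta$. It vanishes once $\delta\le\delta_n$. Thus $c(\sigma)=\int_{S^n}a(\sigma)$ is a real $n$-cocycle on $\mathcal K$, and $c([X])=\pm\deg f$.

The edges of $\mathcal K_B$, and its simplices belonging to $X$, lie within distance $2r$ of $B$. So $f$ maps them into the tree. Hence $a$ vanishes on $\mathcal K_B$ in dimensions at least $2$, and $c$ is a relative cocycle. Proposition 6.1 gives $c([X])=0$, so $\deg f=0$. ∎

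### Two by-products

**Corollary 6.3.** Let $n\ge3$. A closed oriented $n$-manifold with $\mathrm{scal}\ge1$ has rational filling radius at most $r_n+1$. No closed aspherical $n$-manifold has positive scalar curvature.

*Proof.* For the first claim, take $B=\emptyset$ in Proposition 6.1 and extend the Kuratowski embedding of the vertices linearly over $\mathcal K$.

For the second, scale so that the universal cover $\widetilde N$ has $\mathrm{scal}\ge1$. Let $X$ be the double of a very large domain around a point $x_0$, with $B$ the second half. By uniform contractibility, the identity extends over the simplices of the $(n+1)$-skeleton of $\mathcal K$ far from $B$, as a map into $\widetilde N$. Each simplex has image of diameter bounded independently of the domain.

Compose with a degree-one map $\widetilde N\to S^n$ that is constant outside a small ball about $x_0$, and extend by that constant. The resulting class in $H^n(\mathcal K,\mathcal K_B)$ evaluates to $1$ on $[X]$. This contradicts Proposition 6.1. ∎
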